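\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\sfd}{\mathsf{d}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\FF}{\mathrm{F}_4^{-20}}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\md}{\mathrm{md}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
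\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Fixed points for rank one lattices]{Fixed points for quaternionic and Cayley hyperbolic lattices\\ in nonpositively curved spaces of small dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a lattice in $\Sp(n,1)$ fixes a point whenever it acts by isometries on a complete $\CAT(0)$ space of dimension less than $2n-4$. For lattices in $\FF$ the same holds up to dimension six. No manifold or polyhedral structure is assumed, and the results extend to Busemann spaces and injective metric spaces. Thus the least dimension of a Hadamard manifold on which a lattice in $\Sp(n,1)$ acts without fixed points has order $n$. This solves, up to a factor tending to two, the nonpositively curved case of a problem left open by Bestvina and Feighn.
\end{abstract}

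\maketitle

\noindent\underline{\smash{Keywords}}: fixed point properties, rank one lattices, $\CAT(0)$ spaces, barycenters, Weitzenb\"ock formulas.

\section{Introduction and main results}

A lattice $\Gamma$ in a noncompact simple Lie group acts without fixed points on the associated symmetric space $X$. One way to measure its rigidity is to ask whether it can do so on a nonpositively curved space smaller than $X$. In higher rank the answer for manifolds is due to Bestvina and Feighn \cite{BF}: if $\Gamma$ acts by isometries on a Hadamard manifold $Y$, then
\begin{equation}\label{eq:BF}
\rk X\ge 2,\quad \dim Y<\dim X\quad\implies\quad \Gamma\text{ fixes a point of }Y.
\end{equation}
Nothing of this kind holds for all real or complex hyperbolic lattices, some of which act on $\R$ by translations. The remaining cases, the quaternionic hyperbolic spaces and the Cayley plane, are left open in \cite{BF}.

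Two standard tools are missing there. The proof of \eqref{eq:BF} uses the normal subgroup theorem to reduce to proper actions, whereas a lattice of rank one has many infinite proper quotients. On the other hand, the harmonic map method of Corlette \cite{Cor} and Mok--Siu--Yeung \cite{MSY} requires, in rank one, that the target have nonpositive curvature operator or nonpositive complex sectional curvature. From dimension four on, these conditions are stronger than nonpositive sectional curvature. The conclusion of that method, namely that the harmonic map is totally geodesic, is in fact false under the weaker assumption (see Remark \ref{rmk:limits}).

Our goal is to show that an implication like \eqref{eq:BF} nevertheless holds up to about half the dimension of $X$. The only feature of nonpositive curvature that we need is the following one. We write $\mathcal P_1(Y)$ for the Radon probability measures on a metric space $Y$ with finite first moment, and $W_1$ for the $1$-Wasserstein distance.

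\begin{definition}[Barycentric actions]\label{def:bar}
Let $L\ge1$. An isometric action of a group $\Gamma$ on a nonempty complete metric space $(Y,\sfd)$ is \emph{$L$-barycentric} if there is a $\Gamma$-equivariant map $\beta\colon\mathcal P_1(Y)\to Y$ such that
\begin{equation}\label{eq:bar}
\beta(\delta_y)=y,\qquad \sfd(\beta(\mu),\beta(\nu))\le L\,W_1(\mu,\nu),\qquad\forall\, y\in Y,\ \mu,\nu\in\mathcal P_1(Y).
\end{equation}
\end{definition}

All isometric actions on complete $\CAT(0)$ spaces, complete Busemann spaces and injective metric spaces are $1$-barycentric (see \textsection\ref{sec:bar}). By $\dim Y$ we mean the supremum of the covering dimensions of the compact subsets of $Y$. For a $\CAT(0)$ space this is Kleiner's geometric dimension \cite{Kle}.

\begin{theorem}[Quaternionic hyperbolic lattices]\label{thm:quat}
Let $\Gamma$ be a lattice in $\Sp(n,1)$, $n\ge3$. Every $1$-barycentric action of $\Gamma$ on a complete metric space $Y$ with
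\[
\dim Y<2n-4
\]
has a fixed point. In particular, this applies to every isometric action on a complete $\CAT(0)$, Busemann or injective space of such dimension.
\end{theorem}

\begin{theorem}[Cayley hyperbolic lattices]\label{thm:oct}
Let $\Gamma$ be a lattice in $\FF$. Every $1$-barycentric action of $\Gamma$ on a complete metric space $Y$ with $\dim Y\le6$ has a fixed point.
\end{theorem}

The lattice need not be cocompact, the space need not be locally compact, and nothing is assumed about the action at infinity. Since $\dim X=4n$ in the quaternionic case, the least dimension of a Hadamard manifold, or of a complete $\CAT(0)$ space, on which $\Gamma$ acts without fixed points lies between $2n-4$ and $4n$. To our knowledge it was not known to tend to infinity with $n$, even for manifolds. We stress that we determine its order of growth and not its exact value: whether \eqref{eq:BF} holds in the remaining range $2n-4\le\dim Y<4n$ is not decided here.

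The case of manifolds has a topological consequence.

\begin{cor}[Maps to nonpositively curved manifolds]\label{cor:maps}
Let $M$ be a complete quaternionic hyperbolic manifold of finite volume and real dimension $4n$, $n\ge3$. Every continuous map from $M$ to a complete Riemannian manifold of nonpositive sectional curvature and dimension less than $2n-4$ is null-homotopic.
\end{cor}

A bound linear in $n$ survives when the barycenter map is merely Lipschitz.

\begin{theorem}[Lipschitz barycenters]\label{thm:lip}
Let $\Gamma$ be a lattice in $\Sp(n,1)$, $n\ge4$. Every $L$-barycentric action of $\Gamma$ on a complete metric space $Y$ with $\dim Y\le n/(4L^8)$ has a fixed point.
\end{theorem}

Letting $n$ vary, we can remove the restrictions on both $L$ and the dimension.

\begin{cor}[All finite dimensions]\label{cor:group}
There is an infinite, finitely generated, torsion-free group whose $L$-barycentric actions on finite-dimensional complete metric spaces all have fixed points, for every $L\ge1$.
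\end{cor}

Such a group cannot be hyperbolic, since a hyperbolic group acts properly on a finite-dimensional injective space \cite{Lang}.

\subsection*{Overview of the strategy}
We do not construct harmonic maps. We start from an equivariant locally Lipschitz map $u\colon X\to Y$ and regularize it with the heat kernel of $X$,
\[
\Phi u(x)\coloneqq\beta\big(u_*(p_t(x,\cdot)\,\vol)\big).
\]
Averaging operators of this type are due to Jost \cite{Jost} and Sturm \cite{Stu05}. The idea of finding fixed points through the decay of an energy along an iteration or a flow appears in \cite{Gro,IN}. What has to be found is a quantity that decays.

We use the $L^2$ norm on $\Gamma\backslash X$ of a nonnegative symmetric $2$-tensor $T$ bounding the square of the metric differential of $u$. Write $\mathrm{Ric}=-Kg$. By the Bochner formula for $1$-forms, $e^{2Kt}P_tT$ is such a bound for $\Phi u$ when $L=1$, where $P_t$ is the heat semigroup on tensors. The factor $e^{2Kt}$ is a loss, and it is compensated as follows. The metric differential has rank at most $\dim Y$. Hence each bound can be compressed to one of rank at most $\dim Y$, and then
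\begin{equation}\label{eq:trace intro}
(\tr T)^2\le \dim Y\cdot|T|^2 .
\end{equation}
This forces a definite part of $T$ to be trace-free. On trace-free tensors, Weitzenb\"ock formulas adapted to the holonomy give $\|P_t\|\le e^{-\lambda t}$, and in the quaternionic case $\lambda=16n$ while $2K=8n+16$. The gain exceeds the loss when
\[
\Big(1-\frac{\dim Y}{\dim X}\Big)\lambda>2K,
\]
that is, when $\dim Y<2n-4$. The Weitzenb\"ock formulas are applied only to tensors on $\Gamma\backslash X$, so no curvature tensor of $Y$ ever enters.

The spectral gap is proved in \textsection\ref{sec:gap} and the estimate for $\Phi$ in \textsection\ref{sec:reg}. The iteration is carried out in \textsection\ref{sec:main}.

\section{Preliminaries}

\subsection{The symmetric spaces}\label{sec:X}
From now on $X$ is either the quaternionic hyperbolic space $\mathbf H^n_{\mathbb H}$, $n\ge2$, or the Cayley plane $\mathbf H^2_{\mathbb O}$, and $G$ is $\Sp(n,1)$ or $\FF$ accordingly. The metric $g$ has sectional curvature ranging over $[-4,-1]$. We set $N\coloneqq\dim X$, write $\mathrm{Ric}=-Kg$, and denote by $Q$ the mean curvature of the horospheres. Balls of radius $R$ have volume at most $Ce^{QR}$. The table lists these constants and defines a fourth one, $\lambda$:
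\begin{equation}\label{eq:table}
\begin{array}{c|cccc}
X&N&K&Q&\lambda\\ \hline
\mathbf H^n_{\mathbb H}&4n&4n+8&4n+2&16n\\
\mathbf H^2_{\mathbb O}&16&36&22&120
\end{array}
\end{equation}
We fix $o\in X$ and put $r(x)\coloneqq d_X(o,x)$.

Until the end of \textsection\ref{sec:reg}, $\Gamma$ is a \emph{torsion-free} lattice in $G$. Then $M\coloneqq\Gamma\backslash X$ is a complete manifold of finite volume. Tensor fields on $M$ are identified with $\Gamma$-invariant ones on $X$, and symmetric $2$-tensors with self-adjoint endomorphisms. We write $|\cdot|$ for the pointwise Hilbert--Schmidt norm and $\|\cdot\|$ for the norm of $L^2(M)$.

\subsection{Barycenters}\label{sec:bar}
We use $W_1$ through the Kantorovich--Rubinstein formula
\begin{equation}\label{eq:KR}
W_1(\mu,\nu)=\sup\Big\{\int f\,d\mu-\int f\,d\nu\ :\ f\colon Y\to\R\text{ is $1$-Lipschitz}\Big\}.
\end{equation}
In a complete $\CAT(0)$ space the usual barycenter satisfies \eqref{eq:bar} with $L=1$ and commutes with isometries \cite[Theorem 6.3]{Stu03}.

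More generally, a \emph{reversible conical bicombing} is a choice of constant speed geodesics $\sigma_{xy}\colon[0,1]\to Y$ from $x$ to $y$ such that $\sigma_{xy}(s)=\sigma_{yx}(1-s)$ and
\[
\sfd(\sigma_{xy}(s),\sigma_{x'y'}(s))\le(1-s)\,\sfd(x,x')+s\,\sfd(y,y').
\]
On a complete space it determines a map $\beta$ which satisfies \eqref{eq:bar} with $L=1$ and commutes with the isometries preserving $\sigma$. This is proved in \cite[Section 3]{Bas}, following \cite{EH,Nav}. Busemann spaces carry such a bicombing, invariant under all isometries, because their geodesics are unique and their distance is convex. Injective spaces carry one by \cite[Proposition 3.8]{Lang}.

\subsection{Metric differentials}
Let $u\colon X\to Y$ be a locally Lipschitz map into a metric space. By Kirchheim's theorem \cite[Theorem 2]{Kir}, applied in charts, for a.e.\ $x\in X$ there is a seminorm $\md_xu$ on $T_xX$ such that
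\begin{equation}\label{eq:md}
\sfd\big(u(\exp_xv),u(\exp_xw)\big)=\md_xu(v-w)+o(|v|+|w|)\qquad\text{as }v,w\to0.
\end{equation}
It depends measurably on $x$. The dimension of $Y$ enters the paper only through the next observation.

\begin{lemma}[Rank bound]\label{lem:rank}
Whenever \eqref{eq:md} holds, the kernel of $\md_xu$ has codimension at most $\dim Y$.
\end{lemma}

\begin{proof}
Let $v_1,\dots,v_k$ be a basis of a complement of the kernel, and define
\[
\phi(s)\coloneqq u\Big(\exp_x\Big(\eps\sum_is_iv_i\Big)\Big),\qquad s\in[-1,1]^k.
\]
The seminorm $\md_xu$ is a norm on the span of the $v_i$. By \eqref{eq:md}, if $\eps>0$ is small, the images $A_i^+$ and $A_i^-$ of the faces $\{s_i=1\}$ and $\{s_i=-1\}$ are disjoint for each $i$. Hence the compact set $Z\coloneqq\phi([-1,1]^k)$ is covered by the $2^k$ relatively open sets $Z\setminus(A_1^{\pm}\cup\dots\cup A_k^{\pm})$.

If $\dim Z<k$, this cover has a finite open refinement of multiplicity at most $k$. Its preimage is an open cover of the cube, of multiplicity at most $k$, no member of which meets two opposite faces. This contradicts Lebesgue's covering theorem.
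\end{proof}

\subsection{The heat semigroup on tensors}\label{sec:heat}
Let $p_t$ be the kernel of $e^{t\Delta}$ on $X$. It obeys the Gaussian bound
\begin{equation}\label{eq:gauss}
p_t(x,y)\le C_t\,e^{-d_X(x,y)^2/(5t)}.
\end{equation}
Let $(\xi_t)$ be the diffusion generated by $\Delta$, and let $\tau_t\colon T_{\xi_0}X\to T_{\xi_t}X$ be the stochastic parallel transport, which is a linear isometry. For a covariant tensor field $S$ we set
\begin{equation}\label{eq:Pt}
(P_tS)_x(v_1,\dots,v_k)\coloneqq\mathbb E_x\big[S_{\xi_t}(\tau_tv_1,\dots,\tau_tv_k)\big].
\end{equation}
We need three standard facts, for which we refer to \cite{Bak} and \cite[Chapter 7]{Hsu}.
\begin{enumerate}[label=\alph*)]
\item\label{it:a} We have $|P_tS|\le P_t|S|$. By \eqref{eq:gauss}, for each $a>0$ the operator $P_t$ is therefore continuous from $L^1(e^{-ar}\vol)$ to the space of continuous tensor fields with locally uniform convergence.
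\item\label{it:b} On $\Gamma$-invariant fields in $L^2(M)$ we have $P_t=e^{-t\nabla^*\nabla}$, where $\nabla^*\nabla$ is the Friedrichs extension of the rough Laplacian of $M$. Indeed $\xi_t$ and $\tau_t$ project to the corresponding objects on $M$.
\item\label{it:c} Since $\mathrm{Ric}=-Kg$, the Bochner formula for $1$-forms gives, for $h\in C_c^\infty(X)$,
\begin{equation}\label{eq:comm}
dP_th=e^{Kt}P_t(dh).
\end{equation}
\end{enumerate}
By cut-off, mollification and \ref{it:a}, identity \eqref{eq:comm} extends to every locally Lipschitz $h$ with $h,|dh|\in L^1(e^{-ar}\vol)$ for some $a>0$. For such $h$ the function $P_th$ is of class $C^1$.

\begin{lemma}[Weighted bounds]\label{lem:weight}
For every $t>0$ there is $C=C(\Gamma,o,t)$ such that every $\Gamma$-invariant function $f\ge0$ in $L^2(M)$ satisfies
\begin{equation}\label{eq:weight}
\int_Xe^{-4Qr}f^2\,d\vol\le C\|f\|^2,\qquad P_tf\le Ce^{2Qr}\|f\|\quad\text{on }X.
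\end{equation}
\end{lemma}

\begin{proof}
If $x$ lies in the Dirichlet domain centered at $o$, then $r(x)\le r(\gamma x)$, and so $r(\gamma o)\le2r(\gamma x)$ for all $\gamma\in\Gamma$. Consequently
\[
\sum_\gamma e^{-4Qr(\gamma x)}\le\sum_\gamma e^{-2Qr(\gamma o)}.
\]
The last sum is finite, because a ball of radius $R$ about $o$ contains $O(e^{QR})$ orbit points. Unfolding the integral gives the first bound. By the Cauchy--Schwarz inequality,
\[
P_tf(x)^2\le C\|f\|^2\,e^{4Qr(x)}\int_Xp_t(x,y)^2e^{4Qd_X(x,y)}\,d\vol(y).
\]
The last integral is finite by \eqref{eq:gauss} and does not depend on $x$.
\end{proof}

\section{A spectral gap for trace-free symmetric tensors}\label{sec:gap}

This section is devoted to the following estimate.

\begin{prop}[Spectral gap]\label{prop:gap}
Let $\lambda$ be as in \eqref{eq:table}. Every smooth, compactly supported, trace-free symmetric $2$-tensor $S$ on $M$ satisfies
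\begin{equation}\label{eq:gap}
\|\nabla S\|^2\ge\lambda\|S\|^2.
\end{equation}
Consequently $\|P_tS\|\le e^{-\lambda t}\|S\|$ for every trace-free symmetric $2$-tensor $S$ in $L^2(M)$.
\end{prop}

The technique is known. Eigenvalue bounds of this kind on quaternionic K\"ahler manifolds are due to Semmelmann--Weingart \cite{SW02} and Homma \cite{Hom}, and the formalism for a general holonomy group is developed in \cite{SW10}. Since the exact constants matter, we give a full proof in both cases.

\subsection{Weitzenb\"ock formulas}
Put $V\coloneqq T_oX$. The Levi-Civita connection of $M$ reduces to the group $H=\Sp(n)\Sp(1)$ or $H=\Spin(9)$. Thus $H$-invariant tensors on $V$ define parallel tensors on $M$, and $H$-invariant subspaces define parallel subbundles.

We equip $\mathfrak{so}(V)$ with the product $\la A,B\ra=-\frac12\tr(AB)$ and let it act on tensors by derivations. With $R(v,w)=\nabla^2_{v,w}-\nabla^2_{w,v}$ and an orthonormal basis $(e_i)$, set
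\[
\RR(B)\coloneqq\frac12\sum_iR(e_i,Be_i),\qquad B\in\mathfrak{so}(V).
\]
This is the negative of the curvature operator. It is self-adjoint and $H$-equivariant, takes values in the Lie algebra of $H$, and has trace $NK/2$.

For an $H$-invariant subspace $\mathfrak h\subset\mathfrak{so}(V)$ with orthonormal basis $(B_\alpha)$, we define a self-adjoint operator on $V\otimes S^2V$ by
\[
\BB_{\mathfrak h}\coloneqq-\sum_\alpha B_\alpha\otimes B_\alpha .
\]

\begin{lemma}[Weitzenb\"ock identity]\label{lem:weitz}
Every smooth, compactly supported symmetric $2$-tensor $S$ on $M$ satisfies
\begin{equation}\label{eq:weitz}
\int_M\la\BB_{\mathfrak h}\nabla S,\nabla S\ra=\int_M\sum_\alpha\la\RR(B_\alpha)S,B_\alpha S\ra .
\end{equation}
\end{lemma}

\begin{proof}
The tensor $\sum_\alpha B_\alpha\otimes B_\alpha$ is parallel. Hence $Z\coloneqq\sum_{\alpha,i}\la B_\alpha\nabla_iS,S\ra B_\alpha e_i$ is a well-defined vector field, and
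\[
\operatorname{div}Z=\sum_{\alpha,i,j}\la B_\alpha e_i,e_j\ra\Big(\la B_\alpha\nabla^2_{j,i}S,S\ra+\la B_\alpha\nabla_iS,\nabla_jS\ra\Big).
\]
Since $B_\alpha$ is skew, $\sum_{i,j}\la B_\alpha e_i,e_j\ra\nabla^2_{j,i}S=-\RR(B_\alpha)S$. The first terms therefore add up to $\sum_\alpha\la\RR(B_\alpha)S,B_\alpha S\ra$. The second ones add up to $-\la\BB_{\mathfrak h}\nabla S,\nabla S\ra$. It remains to integrate.
\end{proof}

Suppose now that $\mathfrak h$ is a simple ideal of the Lie algebra of $H$, with half-sum of positive roots $\rho$. On an irreducible module of highest weight $\nu$, the Casimir operator $-\sum_\alpha B_\alpha^2$ is the scalar $C(\nu)\coloneqq\la\nu,\nu+2\rho\ra$. Let $W\subset S^2V$ be $H$-invariant, and assume that $V\otimes\C$ and $W\otimes\C$ are isotypic $\mathfrak h$-modules, with highest weights $\eps$ and $\mu\ne0$. Expanding the Casimir operator of the tensor product shows that
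\begin{equation}\label{eq:Beig}
\BB_{\mathfrak h}=\tfrac12\big(C(\nu)-C(\mu)-C(\eps)\big)
\end{equation}
on each constituent of $V\otimes W\otimes\C$ of highest weight $\nu$.

\begin{cor}\label{cor:weight}
In this situation, if $\RR=c\cdot\mathrm{Id}$ on $\mathfrak h$, then every smooth compactly supported section $S$ of the bundle defined by $W$ satisfies
\begin{equation}\label{eq:ratio}
\|\nabla S\|^2\ge c\,\frac{\la\mu,\mu+2\rho\ra}{\la\mu,\eps\ra}\,\|S\|^2 .
\end{equation}
\end{cor}

\begin{proof}
For $\nu$ as in \eqref{eq:Beig}, the difference $\mu+\eps-\nu$ is a sum of positive roots. Hence
\[
C(\mu+\eps)-C(\nu)=\la\mu+\eps-\nu,\ \mu+\eps+\nu+2\rho\ra\ge0.
\]
It follows that $\BB_{\mathfrak h}\le\la\mu,\eps\ra$ on $V\otimes W$. The right-hand side of \eqref{eq:weitz} equals $c\,C(\mu)\|S\|^2$, and the claim follows.
\end{proof}

The quotient in \eqref{eq:ratio} does not depend on the normalization of the product on weights.

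\subsection{Computation of the constants}

\begin{proof}[Proof of Proposition \ref{prop:gap}]
The bound on $P_t$ follows from \eqref{eq:gap} and \ref{it:b}. To prove \eqref{eq:gap} we may assume that $S$ takes values in one irreducible summand of the space $S^2_0V$ of trace-free tensors, because the summands define orthogonal parallel subbundles.

\smallskip
\noindent\textsc{Case $X=\mathbf H^n_{\mathbb H}$.} In terms of a quaternionic triple $J_1,J_2,J_3$,
\[
R(v,w)z=\la v,z\ra w-\la w,z\ra v+\sum_a\big(\la J_av,z\ra J_aw-\la J_aw,z\ra J_av-2\la v,J_aw\ra J_az\big).
\]
This gives
\[
\RR(B)=B-\sum_aJ_aBJ_a-\sum_a\tr(J_aB)J_a.
\]
In particular $\RR=4$ on $\mathfrak{sp}(n)$, the commutant of the $J_a$, and $\RR=4n$ on $\mathfrak{sp}(1)$, their span.

Let $E=\C^{2n}$ and $F=\C^2$ be the standard modules of $\Sp(n)$ and $\Sp(1)$. Then
\[
V\otimes\C=E\otimes F,\qquad S^2_0V\otimes\C=\Lambda^2_0E\ \oplus\ (S^2E\otimes S^2F).
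\]
Both summands are defined over $\R$, the first one consisting of the $\Sp(1)$-invariant tensors.

For the first summand we take $\mathfrak h=\mathfrak{sp}(n)$. Here $\eps=(1,0,\dots,0)$, $\mu=(1,1,0,\dots,0)$ and $\rho=(n,n-1,\dots,1)$, so the constant in \eqref{eq:ratio} is $4\cdot4n/1=16n$. For the second we take $\mathfrak h=\mathfrak{sp}(1)$. Here $\eps=1$, $\mu=2$ and $\rho=1$, so the constant is $4n\cdot8/2=16n$.

\smallskip
\noindent\textsc{Case $X=\mathbf H^2_{\mathbb O}$.} The algebra $\mathfrak h=\mathfrak{spin}(9)$ is simple of dimension $36$, and $\tr\RR=288$. Thus $\RR=8$ on $\mathfrak h$ and $\RR=0$ on $\mathfrak h^\perp$. The module $V$ is the spin module, so
\[
\eps=\big(\tfrac12,\tfrac12,\tfrac12,\tfrac12\big),\qquad\rho=\big(\tfrac72,\tfrac52,\tfrac32,\tfrac12\big),\qquad S^2_0V=\R^9\oplus\Lambda^4\R^9 .
\]
For the summand $\R^9$ we have $\mu=(1,0,0,0)$, and \eqref{eq:ratio} gives the constant $8\cdot8/\frac12=128$.

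The summand $W=\Lambda^4\R^9$, with $\mu=(1,1,1,1)$, requires two identities. Taking the trace of the Casimir operator on $V$ gives $C(\eps)=2\cdot36/16=9/2$. Our product on weights is therefore one half of the standard one, and $C(\mu)=10$. Lemma \ref{lem:weitz} yields
\begin{equation}\label{eq:two}
\int_M\la\BB_{\mathfrak h}\nabla S,\nabla S\ra=\int_M\la\BB_{\mathfrak{so}(V)}\nabla S,\nabla S\ra=80\|S\|^2 .
\end{equation}
Since $2\cdot80-\frac12\cdot80=120$, it suffices to show that
\begin{equation}\label{eq:pointwise}
2\BB_{\mathfrak h}-\tfrac12\BB_{\mathfrak{so}(V)}\le1\qquad\text{as quadratic forms on }V\otimes W.
\end{equation}

The weights of $V$ are $(\pm\frac12,\pm\frac12,\pm\frac12,\pm\frac12)$. Hence $V\otimes W\otimes\C=U_0\oplus\dots\oplus U_4$, where the highest weight of $U_j$ has $j$ entries $\frac32$ followed by $4-j$ entries $\frac12$. These modules are pairwise inequivalent and both forms in \eqref{eq:pointwise} are invariant, so we can check the inequality on each $U_j$ separately. By \eqref{eq:Beig},
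\begin{equation}\label{eq:values}
2\BB_{\mathfrak h}=-10,\ -\tfrac{11}2,\ -2,\ \tfrac12,\ 2\qquad\text{on }U_0,\ U_1,\ U_2,\ U_3,\ U_4\text{ respectively.}
\end{equation}

For an orthonormal basis $(B_\alpha)$ of $\mathfrak{so}(V)$ we have $-\sum_\alpha B_\alpha v\otimes B_\alpha w=w\otimes v-\la v,w\ra g$. Let $A=(A_{ijk})\in V\otimes S^2V$, let $\mathrm{Sym}\,A$ be its total symmetrization, and put $(\delta A)_k\coloneqq\sum_iA_{iik}$. Then
\begin{equation}\label{eq:so}
-\tfrac12\la\BB_{\mathfrak{so}(V)}A,A\ra=|\delta A|^2-\sum_{i,j,k}A_{ijk}A_{jik}=|\delta A|^2+\tfrac12|A|^2-\tfrac32|\mathrm{Sym}\,A|^2 .
\end{equation}
The map $\delta$ is equivariant with values in $V$, so it vanishes on $U_1,\dots,U_4$. Moreover $\delta\delta^*=\frac{N+1}2$, which gives $|\delta A|^2\le\frac{17}2|A|^2$. Finally, the highest weight $3\eps$ of $U_4$ occurs only once in $V^{\otimes3}\otimes\C$, so $U_4$ consists of totally symmetric tensors.

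By \eqref{eq:values} and \eqref{eq:so}, the left-hand side of \eqref{eq:pointwise} is at most $-10+9$ on $U_0$ and at most $\frac12+\frac12$ on $U_1,U_2,U_3$. On $U_4$ it equals $2-1$. This proves \eqref{eq:pointwise}.
\end{proof}

\section{Regularization of equivariant maps}\label{sec:reg}

Throughout this section we fix an $L$-barycentric action of $\Gamma$ on $Y$, with barycenter map $\beta$, and a number $\theta\in(0,1)$ such that $\dim Y\le\theta N$.

\subsection{Dominating tensors}

\begin{definition}[Admissible pairs]\label{def:adm}
A measurable field $T$ of nonnegative symmetric $2$-tensors \emph{dominates} a locally Lipschitz map $u\colon X\to Y$ if, for a.e.\ $x\in X$,
\[
\md_xu(v)^2\le T_x(v,v),\qquad\forall\,v\in T_xX.
\]
The pair $(u,T)$ is \emph{admissible} if in addition:
\begin{enumerate}[label=\roman*)]
\item $u$ is $\Gamma$-equivariant, and $\sfd(u(\cdot),u(o))\le Ae^{ar}$ for some constants $A,a$;
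\item $T$ is $\Gamma$-invariant, $\|T\|<\infty$, and $\rk T\le\theta N$ almost everywhere.
\end{enumerate}
\end{definition}

The rank condition can always be arranged, even when the seminorms $\md_xu$ are not Euclidean.

\begin{lemma}[Compression]\label{lem:compress}
Let $u\colon X\to Y$ be locally Lipschitz and equivariant, and let $S$ be a $\Gamma$-invariant tensor dominating $u$. Then $u$ is dominated by a $\Gamma$-invariant tensor $T$ such that, almost everywhere,
\begin{equation}\label{eq:compress}
\rk T\le\theta N,\qquad |T|^2=\la T,S\ra .
\end{equation}
In particular $|T|\le|S|$.
\end{lemma}

\begin{proof}
Let $\Pi_x$ be the orthogonal projection of $T_xX$ onto $(\ker\md_xu)^\perp$. The field $\Pi$ is $\Gamma$-invariant. It is measurable because
\[
|\Pi_xv|=\lim_{m\to\infty}\ \inf_w\big(|v-w|+m\,\md_xu(w)\big),
\]
where $w$ may be restricted to a countable dense set. Put $T\coloneqq\Pi S\Pi$. Since $v-\Pi_xv$ lies in the kernel of $\md_xu$,
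\[
\md_xu(v)^2=\md_xu(\Pi_xv)^2\le S_x(\Pi_xv,\Pi_xv)=T_x(v,v).
\]
The rank bound follows from Lemma \ref{lem:rank}. The identity in \eqref{eq:compress} holds because $S\mapsto\Pi S\Pi$ is an orthogonal projection for the Hilbert--Schmidt product.
\end{proof}

Next we provide a starting point for the iteration. In the presence of cusps we use the same retraction as in the construction of finite energy maps in \cite{Cor}.

\begin{lemma}\label{lem:start}
There exists an admissible pair.
\end{lemma}

\begin{proof}
By \cite{GR} there is a $\Gamma$-invariant family of open horoballs with pairwise disjoint closures, forming finitely many orbits, such that $\Gamma$ acts cocompactly on the complement $X_0$ of their union. The family is empty if $\Gamma$ is cocompact.

Choose $y_0\in Y$ and a nonnegative $\psi\in C_c^\infty(X)$ with $\sum_\gamma\psi(\gamma^{-1}x)=1$ on the $1$-neighborhood of $X_0$. On this neighborhood define the equivariant map
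\[
w(x)\coloneqq\beta\Big(\sum_{\gamma\in\Gamma}\psi(\gamma^{-1}x)\,\delta_{\gamma y_0}\Big).
\]
By \eqref{eq:bar} and \eqref{eq:KR},
\[
\sfd(w(x),w(x'))\le L\sum_\gamma|\psi(\gamma^{-1}x)-\psi(\gamma^{-1}x')|\,\sfd(\gamma y_0,y_0).
\]
The sum is locally finite, so $w$ is locally Lipschitz. By cocompactness, its local Lipschitz constant is bounded on $X_0$ by some $C_0$.

Let $\pi\colon X\to X_0$ be the retraction that pushes each horoball onto its boundary along the geodesics issuing from its center. Put $s\coloneqq d_X(\cdot,X_0)$. The map $\pi$ is equivariant and locally Lipschitz, and $d\pi$ has operator norm at most $e^{2s}$ because the curvature is at least $-4$. Hence $u\coloneqq w\circ\pi$ is equivariant, grows at most exponentially, and is dominated by $S\coloneqq C_0^2e^{4s}g$.

In each cusp of $M$ the volume element is $e^{-Qs}\,ds\,dA$, where $dA$ is the area element of the compact boundary. Therefore
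\[
\|S\|^2\le C+C\int_0^\infty e^{(8-Q)s}\,ds<\infty,
\]
as $Q\ge10$. We conclude by Lemma \ref{lem:compress}.
\end{proof}

\subsection{The contraction estimate}
Fix $t>0$. If $(u,T)$ is admissible, the measure $u_*(p_t(x,\cdot)\vol)$ belongs to $\mathcal P_1(Y)$ by \eqref{eq:gauss}. We can thus define
\[
\Phi u(x)\coloneqq\beta\big(u_*(p_t(x,\cdot)\vol)\big),\qquad x\in X.
\]
The map $\Phi u$ is equivariant, since $u$ and $\beta$ are equivariant and $p_t$ is invariant. We also set
\begin{equation}\label{eq:kappa}
\kappa\coloneqq L^2e^{2Kt}\big(\theta+(1-\theta)e^{-\lambda t}\big).
\end{equation}

\begin{prop}[Key estimate]\label{prop:key}
Let $(u,T)$ be admissible. Then there is a tensor $T'$ such that $(\Phi u,T')$ is admissible and
\begin{equation}\label{eq:contract}
\|T'\|\le\kappa\|T\|.
\end{equation}
Moreover, for a constant $C=C(\Gamma,o,t,L)$,
\begin{equation}\label{eq:osc}
\sfd(\Phi u(x),\Phi u(o))\le Ce^{Qr(x)}\|T\|^{1/2},\qquad\forall\,x\in X.
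\end{equation}
\end{prop}

\begin{proof}
Set $S\coloneqq L^2e^{2Kt}P_tT$. By Lemma \ref{lem:weight}, both $|T|$ and $|T|^{1/2}$ belong to $L^1(e^{-4Qr}\vol)$. Hence $S$ is a continuous, nonnegative, $\Gamma$-invariant tensor. It lies in $L^2(M)$ by \ref{it:b}, and by \ref{it:a} and \eqref{eq:weight} it satisfies
\begin{equation}\label{eq:Sbound}
|S|\le Ce^{2Qr}\|T\|.
\end{equation}

\smallskip
\noindent\textsc{Step 1: $S$ dominates $\Phi u$.} Let $f\colon Y\to\R$ be $1$-Lipschitz and put $h\coloneqq f\circ u$. At every point where $h$ is differentiable and \eqref{eq:md} holds we have $|dh(v)|\le\md_xu(v)$. Thus $dh\otimes dh\le T$ almost everywhere. Since $h$ also grows at most exponentially, \eqref{eq:comm} applies to it. The law of $\xi_t$ is absolutely continuous, so \eqref{eq:Pt} and Jensen's inequality give, for \emph{every} $x\in X$ and $v\in T_xX$,
\begin{equation}\label{eq:BE}
(dP_th(v))^2=e^{2Kt}\,\mathbb E_x[dh(\tau_tv)]^2\le e^{2Kt}\,\mathbb E_x[T(\tau_tv,\tau_tv)]=L^{-2}S_x(v,v).
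\end{equation}
The right-hand side does not depend on $f$, and $P_th(x)$ is the integral of $f$ against $u_*(p_t(x,\cdot)\vol)$.

Let $c\colon[0,1]\to X$ be the geodesic from $x$ to $x'$. We integrate the square root of \eqref{eq:BE} along $c$ and take the supremum over $f$. By \eqref{eq:KR} and \eqref{eq:bar} we obtain
\begin{equation}\label{eq:length}
\sfd(\Phi u(x),\Phi u(x'))\le\int_0^1S(\dot c,\dot c)^{1/2}\,ds .
\end{equation}
As $S$ is continuous, $\Phi u$ is locally Lipschitz and is dominated by $S$. Taking $x'=o$ in \eqref{eq:length} and using \eqref{eq:Sbound} gives \eqref{eq:osc}.

\smallskip
\noindent\textsc{Step 2: compression.} Let $T'$ be the tensor provided by Lemma \ref{lem:compress} for $\Phi u$ and $S$. Then $\|T'\|\le\|S\|<\infty$, so the pair $(\Phi u,T')$ is admissible. By \eqref{eq:compress},
\begin{equation}\label{eq:pairing}
\|T'\|^2=L^2e^{2Kt}\int_M\la T',P_tT\ra .
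\end{equation}

\smallskip
\noindent\textsc{Step 3: estimate.} Decompose $T=T_0+T_1$, where $T_1\coloneqq\frac{\tr T}{N}g$ and $T_0$ is trace-free, and do the same for $T'$. Both $T$ and $T'$ have rank at most $\theta N$. The Cauchy--Schwarz inequality for their eigenvalues gives
\begin{equation}\label{eq:tracepart}
|T_1|^2=\frac{(\tr T)^2}{N}\le\theta|T|^2,\qquad |T_1'|^2\le\theta|T'|^2 .
\end{equation}
The semigroup $P_t$ preserves this orthogonal decomposition. It has norm at most $1$ on multiples of $g$, and at most $e^{-\lambda t}$ on trace-free tensors by Proposition \ref{prop:gap}. Hence
\begin{align*}
\int_M\la T',P_tT\ra&\le e^{-\lambda t}\|T_0'\|\|T_0\|+\|T_1'\|\|T_1\|\\
&=e^{-\lambda t}\big(\|T_0'\|\|T_0\|+\|T_1'\|\|T_1\|\big)+(1-e^{-\lambda t})\|T_1'\|\|T_1\|\\
&\le\big(e^{-\lambda t}+(1-e^{-\lambda t})\theta\big)\|T'\|\|T\|,
\end{align*}
where the last line uses \eqref{eq:tracepart}. Together with \eqref{eq:pairing}, this proves \eqref{eq:contract}.
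\end{proof}

\section{Proof of the main results}\label{sec:main}

\subsection{Proof of Theorems \ref{thm:quat}, \ref{thm:oct} and \ref{thm:lip}}
The three theorems are special cases of one criterion, in which $\Gamma$ is again allowed to have torsion.

\begin{theorem}[Fixed point criterion]\label{thm:detailed}
Let $\Gamma$ be a lattice in $G$, and let $N,K,\lambda$ be as in \eqref{eq:table}. Suppose that $L\ge1$, $\theta\in(0,1)$ and $t>0$ satisfy
\begin{equation}\label{eq:criterion}
L^2e^{2Kt}\big(\theta+(1-\theta)e^{-\lambda t}\big)<1.
\end{equation}
Then every $L$-barycentric action of $\Gamma$ on a complete metric space $Y$ with $\dim Y\le\theta N$ has a fixed point.
\end{theorem}

\begin{proof}
The group $\Gamma$ is finitely generated and linear, so by Selberg's lemma it has a torsion-free subgroup of finite index. A point fixed by this subgroup has a finite $\Gamma$-orbit, and the barycenter of the uniform measure on that orbit is fixed by $\Gamma$. We may therefore assume that $\Gamma$ is torsion-free.

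By \eqref{eq:criterion}, the constant $\kappa$ of \eqref{eq:kappa} is less than $1$. Starting from Lemma \ref{lem:start} and iterating Proposition \ref{prop:key}, we obtain admissible pairs $(u_j,T^{(j)})$, $j\ge0$, with
\[
u_{j+1}=\Phi u_j,\qquad\|T^{(j)}\|\le\kappa^j\|T^{(0)}\|.
\]
Put $y_j\coloneqq u_j(o)$. By \eqref{eq:osc} there is a constant $C$, independent of $j$, such that
\begin{equation}\label{eq:decay}
\sfd(u_j(x),y_j)\le C\kappa^{j/2}e^{Qr(x)},\qquad\forall\,x\in X,\ j\ge1.
\end{equation}
Since $y_j=\beta(\delta_{y_j})$, inequalities \eqref{eq:bar}, \eqref{eq:decay} and \eqref{eq:gauss} give
\[
\sfd(y_{j+1},y_j)\le L\int_Xp_t(o,x)\,\sfd(u_j(x),y_j)\,d\vol(x)\le C'\kappa^{j/2}.
\]
Thus $(y_j)$ converges to some $y\in Y$. For each $\gamma\in\Gamma$, equivariance and \eqref{eq:decay} show that
\[
\sfd(\gamma y_j,y_j)=\sfd(u_j(\gamma o),y_j)\to0.
\]
Hence $\gamma y=y$.
\end{proof}

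\begin{proof}[Proof of Theorems \ref{thm:quat} and \ref{thm:oct}]
For $L=1$, the left-hand side of \eqref{eq:criterion} equals $1$ at $t=0$, and its derivative there is $2K-(1-\theta)\lambda$. So \eqref{eq:criterion} holds for small $t>0$ as soon as $\theta<1-2K/\lambda$. Theorem \ref{thm:detailed} then provides a fixed point whenever
\[
\dim Y<N\Big(1-\frac{2K}{\lambda}\Big).
\]
By \eqref{eq:table}, the right-hand side is $2n-4$ for $\Sp(n,1)$ and $32/5$ for $\FF$. The last assertion of Theorem \ref{thm:quat} follows from \textsection\ref{sec:bar}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lip}]
Take $\theta\coloneqq1/(16L^8)$, so that $\theta N=n/(4L^8)$, and choose $t$ with $e^{-\lambda t}=\theta$. For $n\ge4$ we have $1-2K/\lambda=\frac{n-2}{2n}\ge\frac14$. The left-hand side of \eqref{eq:criterion} is therefore
\[
L^2(2-\theta)\,\theta^{1-2K/\lambda}<2L^2\theta^{1/4}=1.\qedhere
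\]
\end{proof}

\begin{remark}[Limits of the result]\label{rmk:limits}
The restriction on $\dim Y$ cannot be replaced by the alternative ``a fixed point or an equivariant totally geodesic copy of $X$''. Let $\Gamma$ be cocompact and torsion-free, and let $g'$ be a $C^2$-small invariant perturbation of $g$ which is not locally symmetric. Then $(X,g')$ is a Hadamard manifold with neither a fixed point nor such a copy.

Our argument stops near half the dimension because $\lambda$ is only about twice $2K$, and it says nothing for $\Sp(2,1)$. Moreover, the higher rank theorem of \cite{BF} gives bounded orbits on every contractible complete Riemannian manifold of dimension less than $\dim X$. We do not address that more general setting, where a barycenter map need not exist.
\end{remark}

\begin{remark}[Previous results]\label{rmk:previous}
For singular targets, the earlier results on these lattices that we know of use a cell structure. They concern Euclidean buildings \cite{GS}, hyperbolic buildings and related complexes \cite{DMV,DM}, and finite-dimensional $\CAT(0)$ cube complexes \cite{NR}. Fixed points on $\CAT(0)$ cell complexes of dimension at most $d$ are the subject of Farb's property $\mathrm{FA}_d$ \cite{Farb}. Fr\k{a}czyk and Lowe \cite{FL} proved $\mathrm{FA}_2$ for cocompact lattices in $\FF$. The recent paper \cite{BBBS} finds finite orbits on contractible complexes of dimension below the real rank, which carries no information in rank one. For uniformly convex Busemann targets, superrigidity is known for cocompact irreducible lattices in products \cite{GKM}.
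\end{remark}

\subsection{Proof of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor:maps}]
Let $f\colon M\to Z$ be the map, with $Z$ connected. The isometry group of $\mathbf H^n_{\mathbb H}$ is $\Sp(n,1)/\{\pm1\}$, so $\pi_1(M)$ is a quotient of a lattice in $\Sp(n,1)$. Through $f_*$, this lattice acts by deck transformations on the Hadamard manifold $\widetilde Z$. By Theorem \ref{thm:quat} it fixes a point. Deck transformations act freely, hence $f_*$ is trivial. Since $Z$ is aspherical, $f$ is null-homotopic.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:group}]
For each $n\ge4$ choose a torsion-free cocompact lattice $\Gamma_n<\Sp(n,1)$, which exists by \cite{Bor}. Each $\Gamma_n$ is a non-elementary hyperbolic group. Any two non-elementary torsion-free hyperbolic groups have a common quotient of the same kind, by Ol'shanskii's theorem \cite[Theorem 2]{Ols} applied to their free product.

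Put $\Lambda_4\coloneqq\Gamma_4$, let $\Lambda_{n+1}$ be such a common quotient of $\Lambda_n$ and $\Gamma_{n+1}$, and let $\Lambda$ be the direct limit. This group is finitely generated, and any finite set of its relations already holds in some $\Lambda_n$. It follows that $\Lambda$ is nontrivial and torsion-free, hence infinite.

By construction $\Lambda$ is a quotient of every $\Gamma_n$. Given an $L$-barycentric action of $\Lambda$ on a finite-dimensional space $Y$, we apply Theorem \ref{thm:lip} to $\Gamma_n$ with $n\ge\max(4,4L^8\dim Y)$.
\end{proof}

\end{document}
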